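\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Fcal}{\mathscr{F}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Vcal}{\mathscr{V}}
\newcommand{\Wcal}{\mathscr{W}}
\newcommand{\hfrak}{\mathfrak{h}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title{Subexponential bounds for the $abc$ conjecture on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
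We prove an effective subexponential form of the $abc$ conjecture on every hyperbolic affine curve over a number field: the logarithmic height of a rational point is $O_\epsilon(R^\epsilon)$, where $R$ is the radical of its denominators. There is no restriction on the genus and the curve need not have non-constant units, so the result contains an effective form of Siegel's theorem on integral points. For algebraic points of bounded degree on a curve with $n\ge 3$ rational points at infinity, the discriminant of the field enters our bound with exponent $1/(n-2)+\epsilon$, and with exponent $1/(2n-4)+\epsilon$ in genus $0$. For large $n$ this is far below the exponent $1/2$ that the regulator contributes in Baker's method. We give applications to Szpiro's conjecture over number fields and to the classical $abc$ conjecture. The proof combines an interpolation determinant, the semistability of symmetric powers of vector bundles, and the box principle.
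\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $abc$ conjecture, Szpiro's conjecture, and the problem of making Siegel's theorem effective all ask for a bound on the height of a point of an affine curve. The bound should involve only the primes where the point fails to be integral and the discriminant of its field of definition. In this article we prove such a bound, unconditionally and effectively, for all hyperbolic affine curves. It has two main features.

(1)\quad \emph{It is subexponential in the radical}. A bound of this strength was recently obtained for the equation $a+b=c$ over $\Q$. We obtain it in every genus and over every number field.

(2)\quad \emph{The exponent of the discriminant tends to $0$} as the number of rational points at infinity grows. Regulators play no role in the proof.

\subsection{The problems}

Let $k$ be a number field and let $U\subseteq \A^r_k$ be a smooth, closed, geometrically irreducible curve. Let $X$ be its smooth completion, $g$ the genus of $X$, and $n\ge 1$ the number of geometric points of $X\smallsetminus U$. The curve $U$ is \emph{hyperbolic} if $2g-2+n>0$, that is, if $g\ge 1$ or $n\ge 3$.

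Let $K/k$ be a finite extension and let $d_K$ be the absolute value of its discriminant over $\Q$. For $P\in U(K)$ we let $h(P)$ be the absolute logarithmic height of $P\in \A^r(K)$. We let $\rad(P)$ be the product of the norms of the primes of $K$ at which some coordinate of $P$ is not integral. The following is a weak form of a conjecture of Vojta \cite{Vojta}.

\begin{conjecture}[The $abc$ conjecture on curves]\label{ConjVojta} Let $U$ be hyperbolic and let $d\ge 1$. For all $K/k$ with $[K:\Q]\le d$ and all $P\in U(K)$ we have
$$
h(P)\ll_{U,d} 1+\log d_K+\log \rad(P).
$$
\end{conjecture}

For $U=\PP^1\smallsetminus\{0,1,\infty\}$ and $K=\Q$ this is the $abc$ conjecture, in the form $\log c\ll \log R$ for coprime positive integers $a+b=c$ with $R=\rad(abc)$. Stewart and Yu \cite{StewartYu} proved $\log c\ll_\epsilon R^{1/3+\epsilon}$. Very recently R. Zhang \cite{Zhang} proposed a proof of $\log c\ll_\epsilon R^\epsilon$. Pasten \cite{PastenBound} then proved
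\begin{equation}\label{EqPasten}
\log\log c\ll \frac{\log R}{\log\log R}
\end{equation}
by combining Zhang's ideas with his bound for products of valuations, which comes from Shimura curves \cite{PastenShimura}. Over number fields, linear forms in logarithms bound the height by a power of the radical \cite{Gyory, Surroca}.

For general $U$ the situation is much worse. Siegel \cite{Siegel} and Mahler proved that there are only finitely many points of $U(k)$ with a given radical, but their argument does not bound the height. Baker's method gives a bound in genus $0$, in genus $1$ \cite{BakerCoates}, and more generally when a finite \'etale cover of $U$ has two units that are independent modulo constants \cite{Bilu}. See \cite{LandesmanPoonen} for obstructions to this approach in higher genus. For a general curve of genus $2$ we know of no unconditional height bound in the published literature. Conditional bounds follow from the $abc$ conjecture \cite{Elkies, Surroca}.

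\subsection{Bounds on all curves} We write $\log_2=\log\log$ and $\log_3=\log\log\log$.

\begin{theorem}[Subexponential $abc$ on curves; cf. Theorem \ref{ThmAllCurves}]\label{ThmIntroMain} Let $U$ be a hyperbolic affine curve over a number field $k$. There is an effectively computable $\kappa=\kappa(U,k)$ such that for all $P\in U(k)$, writing $R=\max\{100,\rad(P)\}$, we have
$$
h(P)\le R^{\kappa(\log_3R)/\log_2R}.
$$
In particular, $h(P)\ll_{U,k,\epsilon}\rad(P)^\epsilon$ for every $\epsilon>0$, with an effective implicit constant.
\end{theorem}

Already when the radical is bounded this has the following consequences.

\begin{corollary}[Effective Siegel theorem; cf. Paragraph \ref{SecSiegel}]\label{CoroIntroSiegel} For every hyperbolic affine curve $U$ over a number field $k$ and every finite set $S$ of primes of $k$, the $S$-integral points of $U$ can be effectively determined. Moreover, there is an algorithm which, given $F\in\Z[x,y]$, decides whether $F(x,y)=0$ has a solution in integers.
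\end{corollary}

\subsection{The discriminant} The bounds supplied by linear forms in logarithms contain the regulator of $K$ as a factor, and in general the regulator can only be bounded by $d_K^{1/2+\epsilon}$. See \cite{PastenThueMahler} for a recent result that attains the exponent $1/2$. Our method goes below it. Put
$$
\rho=\begin{cases}1&\mbox{ if }g=0,\\ 2&\mbox{ if }g\ge 1,\end{cases}
\qquad\mbox{and}\qquad
\theta(g,n)=\frac{\rho}{2(n-2)}\quad (n\ge 3).
$$

\begin{theorem}[Points of bounded degree; cf. Paragraph \ref{SecDisc}]\label{ThmIntroDisc} Suppose that $U$ has $n\ge 3$ points at infinity, all of them $k$-rational. Let $d\ge 1$ and $\epsilon>0$. For all $K/k$ with $[K:\Q]\le d$ and all $P\in U(K)$ we have
$$
h(P)\ll_{U,d,\epsilon} d_K^{\theta(g,n)+\epsilon}\,\rad(P)^\epsilon
$$
with an effective implicit constant.
\end{theorem}

We have $\theta(g,n)<1/2$ for $n\ge 5$, and for $n\ge 4$ in genus $0$. For comparison, the sharp form of Vojta's conjecture bounds the height attached to a divisor of degree $1$, and it gives $\log d_K$ a coefficient inversely proportional to $2g-2+n$.

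Both theorems are deduced from Theorem \ref{ThmMain}. That result allows fields of any degree, and it only requires that most of the height of $P$ come from a given set of primes.

\subsection{Szpiro's conjecture and $abc$ triples} For an elliptic curve $E$ over $K$ we let $h(E)$ be its Faltings height over $K$ and $N_E$ the norm of its conductor. The height form of Szpiro's conjecture predicts $h(E)\ll 1+\log (d_KN_E)$ in bounded degree. Over $\Q$ one knows $h(E)\ll N_E\log\log N_E$ \cite{PastenSzpiro}. Over a fixed totally real field, Theorem 1.19 of \cite{PastenShimura} gives $h(E)\ll N_E^{1+\epsilon}$ for semistable curves satisfying a parity condition. In one-parameter families we obtain subexponential bounds over arbitrary number fields; see \cite{CuevasPasten} for earlier work on such families over $\Q$.

\begin{theorem}[Subexponential Szpiro in families; cf. Paragraph \ref{SecSzpiro}]\label{ThmIntroSzpiro} Let $X$ be a smooth, projective, geometrically irreducible curve of genus $g$ over $k$. Let $j\in k(X)$ be non-constant, and suppose that $g\ge 1$ or that $j$ has at least three distinct poles. Let $d\ge 1$. There is an effective $\kappa$ such that for every $\epsilon>0$, every $K/k$ with $[K:\Q]\le d$, and every elliptic curve $E/K$ whose $j$-invariant lies in $j(X(K))$, we have
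$$
h(E)\ll_{X,j,d,\epsilon} d_K^{\kappa+\epsilon}N_E^\epsilon
$$
with an effective implicit constant. If $j$ has $n\ge 3$ distinct $k$-rational poles, one can take $\kappa=\theta(g,n)$.
\end{theorem}

For instance, one can take $\kappa=1/2$ for elliptic curves with full rational $2$-torsion. For elliptic curves with a rational point of prime order $\ell\ge 11$ one can take $\kappa=2/(\ell-5)$, because $X_1(\ell)$ has $(\ell-1)/2$ rational cusps.

For classical $abc$ triples, Theorem \ref{ThmIntroMain} is weaker than \eqref{EqPasten} by a factor $\log_3R$. Using the same input from Shimura curves as in \cite{PastenBound}, our main estimate improves on \eqref{EqPasten}.

\begin{corollary}[cf. Paragraph \ref{SecABC}]\label{CoroIntroABC} For coprime positive integers with $a+b=c\ge 3$ we have
$$
\log\log c\ll (\log \rad(abc))^{2/3}.
$$
\end{corollary}

Let us be clear about the limits of these results. They remain far from Conjecture \ref{ConjVojta}. They do not make the Mordell conjecture effective, since the radical of a rational point is not known in advance. Theorem \ref{ThmIntroSzpiro} does not apply to the $j$-line itself, so we do not obtain a subexponential Szpiro bound for all elliptic curves.

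\subsection{The method, and its sources} Suppose that the points at infinity $Q_0,\ldots,Q_{n-1}$ are rational, and let $P$ be a point of large height $H$. Take $\Q$-divisors $\Lambda_1,\ldots,\Lambda_m$ of degree $0$ supported on $Q_1,\ldots,Q_{n-1}$. We modify $\bigoplus_i\Ocal(\Lambda_i)$ at $Q_0$, with a small fractional weight, in a direction that involves all the summands. If the $\Lambda_i$ are sufficiently far apart, the result is semistable (Section \ref{SecInterpolation}). Its fibre at $P$ defines a twisted height on $K^m$, and a determinant argument shows that this height cannot be very negative (Section \ref{SecLower}). On the other hand, the number of choices for each $\Lambda_i$ is about $H^{(n-2)/\rho}$. When this number is large in terms of $d_K$ and $\rad(P)$, the box principle produces a choice that violates the lower bound (Section \ref{SecMain}).

The use of the box principle to make the Thue--Siegel method effective on $\mathbb{G}_m$ is due to Bombieri \cite{Bombieri}; see also \cite{BombieriCohen}. Our closest model is Pasten's paper \cite{PastenBound}, which builds on \cite{Zhang}; we know the latter only through the former. From \cite{PastenBound} we take three ideas: monomials whose exponents lie in a thin slab with small slopes, a determinant with two families of rows, and a box principle with correction factors. Semistability has a long history in Diophantine approximation, notably in \cite{FaltingsWustholz}, and our bundles are parabolic bundles in the sense of \cite{MehtaSeshadri}.

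We add the following ingredients. First, units are unnecessary when the slopes are small. The Riemann--Roch spaces that replace the powers of a unit have quadratic height, and this cost is harmless when the coefficients of the $\Lambda_i$ are $O(H^{-1/2})$. Secondly, semistability provides an interpolation theorem in any genus, in place of the argument modulo a prime used in \cite{PastenBound}. Thirdly, we use the proximity of $P$ to $Q_0$ at every place, which makes the error term polynomial in $m$ rather than exponential. Finally, the $n-2$ independent slopes account for the exponent of the discriminant.

\section{General notation}\label{SecNotation}

\subsection{Places} Let $K$ be a finite extension of $k$ and write $d=[K:\Q]$. For a place $v$ of $K$, the absolute value $|-|_v$ extends the usual one on $\Q_v$, and $\omega_v=[K_v:\Q_v]/d$. The product formula reads $\sum_v\omega_v\log|x|_v=0$ for $x\in K^\times$. For a polynomial $F$ we let $\|F\|_v$ be the sum of the absolute values of its coefficients if $v$ is archimedean, and their maximum otherwise. We write $\log^+=\max\{0,\log\}$.

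For a finite set $S$ of primes of $K$ we let $R_S$ be the product of their norms. We let $S'$ be the union of $S$ and the archimedean places. For $P=(z_1,\ldots,z_r)\in U(K)$ we put
$$
h(P)=\sum_v\omega_v\log^+\max_i|z_i|_v,\qquad N_S(P)=\sum_{v\notin S'}\omega_v\log^+\max_i|z_i|_v.
$$
Thus $P$ is $S$-integral if and only if $N_S(P)=0$.

Until the end of Section \ref{SecMain} we assume that $X\smallsetminus U$ consists of $n\ge 3$ points $Q_0,\ldots,Q_{n-1}$, all of them $k$-rational, and we put $D=\sum_jQ_j$. Implicit constants and the constants $c_1,c_2,\ldots$ are effective and depend only on $U\subseteq\A^r_k$. In particular they do not depend on $K$ or $P$. The symbol $O_v(1)$ denotes a quantity bounded in absolute value by an effective number that depends only on $U$ and on the place of $\Q$ below $v$, and that vanishes outside a computable finite set of places of $\Q$. Hence $\sum_v\omega_vO_v(1)=O(1)$.

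For a divisor $E$ on $X$ we write $L(E)=H^0(X,\Ocal(E))\subseteq k(X)$. Multi-indices have non-negative integer entries, and $|y|$ is the sum of the entries of $y$.

\subsection{Local heights}\label{SecLocal} For each $j$ choose an affine open neighborhood $V_j$ of $Q_j$ in $X$ that contains no other $Q_i$, and on which the ideal of $Q_j$ is generated by one function $t_j$. Choose a tuple $w_j=(w_{j1},w_{j2},\ldots)$ of generators of the $k$-algebra $k[V_j]$, all vanishing at $Q_j$, with $w_{j1}=t_j$. Fix polynomials $G_{ji}$ over $k$ such that
\begin{equation}\label{EqG}
w_{ji}=t_j\,G_{ji}(w_j).
\end{equation}

The function $\log^+(1/\max_i|w_{ji}|_v)$, extended by $0$ outside $V_j$, is a local height for the divisor $Q_j$. As the $Q_j$ are distinct, at any given point all of these $n$ functions except the largest are $O_v(1)$. Given $P\in U(K)$ and $v$, we keep the largest of the $n$ values (the first one in case of a tie) and replace the others by $0$. Call the resulting numbers $\ell_{j,v}=\ell_{j,v}(P)\ge 0$. They have the following properties.
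\begin{itemize}
\item[(L1)] For each $v$, at most one of the $\ell_{j,v}$ is non-zero.
\item[(L2)] If $\ell_{j,v}>0$, then $P\in V_j$ and $\max_i|w_{ji}(P)|_v=e^{-\ell_{j,v}}<1$. In this case \eqref{EqG} gives $\ell_{j,v}\le -\log|t_j(P)|_v\le \ell_{j,v}+O_v(1)$.
\item[(L3)] Consider a fixed finite family of functions $\varphi_i\in k[U]$, and let $b_j\ge 0$ be the largest order of a pole of one of them at $Q_j$. Then $\log^+\max_i|\varphi_i(P)|_v=\sum_jb_j\ell_{j,v}+O_v(1)$.
\end{itemize}
These are instances of the standard comparison of local heights, whose constants can be computed from Nullstellensatz identities; see Section 2.2 of \cite{BombieriGubler}. We put
$$
h_j=\sum_v\omega_v\ell_{j,v},\qquad H=h_0.
$$
For a $\Q$-divisor $\Lambda=\sum_j\lambda_jQ_j$ we write $\ell_v(\Lambda)=\sum_j\lambda_j\ell_{j,v}$.

\section{Functions with prescribed poles}

\subsection{Taylor expansions} Fix $j$. We define a linear operator $\nabla=\nabla_j$ on polynomials in the variables $W_1,W_2,\ldots$ corresponding to $w_j$. Put $\nabla 1=0$. For a non-constant monomial $W^e$ put $\nabla W^e=G_{ji}\cdot W^e/W_i$, where $W_i$ is the first variable occurring in it. By \eqref{EqG} we have $F(w_j)=F(0)+t_j\cdot(\nabla F)(w_j)$. Hence for every $l\ge 0$,
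\begin{equation}\label{EqTaylor}
F(w_j)=\sum_{i<l}(\nabla^iF)(0)\,t_j^i+t_j^l\,(\nabla^lF)(w_j),\qquad \log\|\nabla^lF\|_v\le \log\|F\|_v+l\cdot O_v(1).
\end{equation}
Note that if $\ell_{j,v}>0$, then $|F(w_j(P))|_v\le\|F\|_v$ for every polynomial $F$, by (L2).

\subsection{Bases of Riemann--Roch spaces}

\begin{lemma}\label{LemmaBasis} Let $A\ge 1$ be an integer and let $E=\sum_ja_jQ_j$ be a divisor with all $|a_j|\le A$. Then $L(E)$ has a basis each of whose elements $\sigma$ has the following properties.
\begin{itemize}
\item[(i)] For each $j$ we have $\sigma=t_j^{-a_j}F_j(w_j)$, where $F_j$ is a polynomial over $k$ with $\log\|F_j\|_v\le A^\rho\, O_v(1)$.
\item[(ii)] For all $P\in U(K)$ we have $\log|\sigma(P)|_v\le \ell_v(E)+A^\rho\, O_v(1)$.
\end{itemize}
\end{lemma}
\begin{proof} Let $b=2g+1$ and fix a basis $\varphi=(\varphi_i)$ of $L(bD)$. As $\deg(bD)\ge 2g+1$, the monomials of degree $A$ in $\varphi$ span $L(AbD)$; see \cite{Mumford}. This space contains $L(E)$. Each $t_j^b\varphi_i$ belongs to $k[V_j]$. So for a monomial $\varphi^e$ of degree $A$ we can write
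$$
t_j^{Ab}\varphi^e=\Pi_{j,e}(w_j),\qquad \log\|\Pi_{j,e}\|_v\le A\cdot O_v(1).
$$

We claim that $L(E)$ has a basis consisting of functions $\sigma=\sum_ec_e\varphi^e$, where the sum runs over $O(A)$ monomials of degree $A$ and $\log|c_e|_v\le A^\rho O_v(1)$.

Suppose that $g\ge 1$. Choose $O(A)$ monomials forming a basis of $L(AbD)$. By \eqref{EqTaylor}, the condition $\sum_ec_e\varphi^e\in L(E)$ is equivalent to the linear system
$$
\sum_ec_e\,(\nabla^l\Pi_{j,e})(0)=0\qquad(0\le j<n,\quad 0\le l<Ab-a_j).
$$
It has $O(A)$ equations, and its coefficients have absolute value at most $\exp(A\cdot O_v(1))$. By Cramer's rule the solution space has a basis whose non-zero entries are, up to sign, minors of the system. These have absolute value at most $\exp(A^2O_v(1))$, as claimed.

Suppose that $g=0$. Take a coordinate $z$ on $X\simeq\PP^1_k$ with $\zeta_j=z(Q_j)\ne\infty$ for all $j$. We may take $\varphi_i=z^i/\prod_j(z-\zeta_j)$ for $0\le i\le n$. The functions
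$$
\frac{z^l\prod_j(z-\zeta_j)^{A-a_j}}{\prod_j(z-\zeta_j)^A}\qquad(0\le l\le\deg E)
$$
form a basis of $L(E)$. The numerators have degree at most $nA$, and expanding them in powers of $z$ proves the claim.

Item (i) now follows from \eqref{EqTaylor} with $F_j=\nabla^{Ab-a_j}\sum_ec_e\Pi_{j,e}$. If some $\ell_{j,v}$ is positive, then (ii) follows from (i), (L1) and (L2). Otherwise $\log^+|\varphi_i(P)|_v=O_v(1)$ by (L3), and (ii) follows from the claim.
\end{proof}

We deduce an effective form of N\'eron's comparison of heights.

\begin{lemma}\label{LemmaNeron} For all $i,j$ we have $h_i-h_j=O(1)$ if $g=0$, and $h_i-h_j=O(1+\sqrt H)$ if $g\ge 1$.
\end{lemma}
\begin{proof} For an integer $A\ge 1$, the divisor $E=A(Q_i-Q_j)+2gQ_0$ has degree $2g$, so it has no base points. Hence some element $\sigma$ of the basis in Lemma \ref{LemmaBasis} has $\sigma(P)\ne0$. The product formula gives
$$
0\le A(h_i-h_j)+2gH+O(A^2).
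$$
Take $A=1$ if $g=0$ and $A=1+\lceil\sqrt H\rceil$ otherwise. Then exchange $i$ and $j$.
\end{proof}

\section{Interpolation}\label{SecInterpolation}

\subsection{The result}\label{SecSetup} Let $m\ge 2$ and $a\ge 1$ be integers, and put
$$
M=ma,\qquad \delta=m/a,\qquad T=m+n+2g.
$$
Let $\Lambda_1,\ldots,\Lambda_m$ be $\Q$-divisors of degree $0$ supported on $\{Q_1,\ldots,Q_{n-1}\}$. We say that they are \emph{$\delta$-separated} if, whenever $i\ne i'$, some coefficient of $\Lambda_i-\Lambda_{i'}$ is at distance at least $\delta$ from $\Z$.

For a multi-index $y=(y_1,\ldots,y_m)$ with $|y|=M$ we put
$$
E_y=\Big\lfloor\sum_iy_i\Lambda_i\Big\rfloor+TQ_1,
$$
where the integer part is taken coefficient by coefficient. Consider the following space of forms of degree $M$ in the variables $x=(x_1,\ldots,x_m)$:
$$
\Fcal=\bigoplus_{|y|=M}(L(E_y)\otimes_kK)\cdot x^y.
$$
We also use the variables
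$$
u_1=x_1,\qquad u_i=x_i-x_1\quad(2\le i\le m).
$$
Each $F\in\Fcal$ can be written as $F=\sum_yF_yx^y=\sum_\nu F^*_\nu u^\nu$, and all the functions $F_y$ and $F_\nu^*$ are regular at $Q_0$. For $|\nu|=M$ and an integer $0\le l<\delta\nu_1$, we let $J_{\nu,l}(F)$ be the coefficient of $t_0^l$ in the Taylor expansion of $F^*_\nu$ at $Q_0$.

\begin{theorem}\label{ThmInterpolation} Suppose that $\Lambda_1,\ldots,\Lambda_m$ are $\delta$-separated, and let $P\in U(K)$. Then the linear forms $J_{\nu,l}$ $(|\nu|=M,\ 0\le l<\delta\nu_1)$ together with the linear forms $F\mapsto F_y(P)$ $(|y|=M)$ are linearly independent on $\Fcal$.
\end{theorem}

The statement is unaffected by extension of scalars, so in the rest of this section we work over $\bar k$. We use the classical theorem that, on a smooth projective curve in characteristic $0$, the symmetric powers of a semistable vector bundle are semistable. See Corollary 6.4.14 in \cite{Lazarsfeld}.

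\subsection{A semistable bundle} Let $e$ be a common denominator of $\delta$ and of the coefficients of the $\Lambda_i$. Adjoin to $\bar k(X)$ an $e$-th root of a function having a simple zero at each $Q_j$. This gives a Galois cover $\pi:Y\to X$ of smooth projective curves, of degree $e$ and totally ramified over each $Q_j$. Thus $\pi^*\Lambda_i$ and $Z=\pi^*(\delta Q_0)$ are divisors with integer coefficients. Define
$$
\Vcal_0=\bigoplus_{i=1}^m\Ocal_Y(\pi^*\Lambda_i)\cdot x_i,
$$
and let $\Vcal\subseteq\Vcal_0$ be the subsheaf of linear forms whose value at $\xi=(1,\ldots,1)$ vanishes on $Z$. If $\tau$ is a local equation of $Z$, then $\tau u_1,u_2,\ldots,u_m$ is a local basis of $\Vcal$ near $Z$. We have $\deg\Vcal=-\delta e$.

\begin{lemma}\label{LemmaSemistable} If $\Lambda_1,\ldots,\Lambda_m$ are $\delta$-separated, then $\Vcal$ is semistable.
\end{lemma}
\begin{proof} We regard the dual bundles $\Vcal_0^\vee\subseteq\Vcal^\vee$ as subsheaves of the constant sheaf $\bar k(Y)^m$. They agree away from $Z$. Near $Z$, the sheaf $\Vcal^\vee$ is generated by $\Ocal_Y^m$ and $\tau^{-1}\xi$. The quotient $\Vcal^\vee/\Vcal_0^\vee$ has length $\delta e$.

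Suppose that $\Vcal^\vee$ is not semistable, and let $\Wcal$ be its maximal destabilizing subbundle. Its rank is between $1$ and $m-1$, and $\deg\Wcal>0$. By uniqueness, $\Wcal$ is stable under the Galois group of $\pi$. So its generic fibre comes from a subspace $W\subseteq\bar k(X)^m$. Put $\Wcal_0=\Wcal\cap\Vcal_0^\vee$; then $\deg\Wcal\le\deg\Wcal_0+\delta e$.

Suppose first that $W$ is a coordinate subspace. A local section of $\Vcal^\vee$ that has one coordinate equal to $0$ has no pole along $Z$. Hence $\Wcal=\Wcal_0$. This is a direct sum of some of the $\Ocal_Y(-\pi^*\Lambda_i)$, so it has degree $0$, a contradiction.

If $W$ is not a coordinate subspace, then a basis in reduced echelon form has a non-zero entry outside the pivot columns. So $W$ has two non-zero Pl\"ucker coordinates $p_I$ and $p_{I'}$, where $I'$ is obtained from $I$ by replacing one index $i$ by another index $i'$. Put $\phi=p_{I'}/p_I\in\bar k(X)^\times$ and $\Lambda_I=\sum_{l\in I}\Lambda_l$. The $I$-th coordinate $p$ of a local section of $\det\Wcal_0$ satisfies
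$$
\mathrm{div}(p)\ge\pi^*\Lambda_I\qquad\mbox{and}\qquad \mathrm{div}(p)\ge\pi^*(\Lambda_{I'}-\mathrm{div}(\phi)).
$$
Let $B=\Lambda_{i'}-\Lambda_i-\mathrm{div}(\phi)$ and write $B=B^+-B^-$ for its positive and negative parts. The two inequalities show that $\det\Wcal_0$ embeds in $\Ocal_Y(-\pi^*(\Lambda_I+B^+))$. Hence $\deg\Wcal_0\le -e\deg B^+$.

The divisor $\mathrm{div}(\phi)$ on $X$ has integer coefficients. So, by separation, some coefficient of $B$ has absolute value at least $\delta$. As $\deg B=0$, we get $\deg B^+=\deg B^-\ge\delta$. Therefore $\deg\Wcal\le0$, again a contradiction.
\end{proof}

\subsection{Proof of the interpolation theorem}

\begin{proof}[Proof of Theorem \ref{ThmInterpolation}] Let $\Ecal_0=\bigoplus_y\Ocal_X(E_y)x^y$. Near $Q_0$ this sheaf is free on the monomials $u^\nu$. Let $\Ecal\subseteq\Ecal_0$ be the subsheaf that agrees with $\Ecal_0$ away from $Q_0$ and has local basis $t_0^{\lceil\delta\nu_1\rceil}u^\nu$ at $Q_0$. The linear forms in the statement are the coordinates of the map
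$$
H^0(X,\Ecal_0)\to H^0(X,\Ecal_0/\Ecal(-P)).
$$
So it suffices to show that $H^1(X,\Ecal(-P))=0$. By Serre duality, this means that there is no non-zero morphism $\Ecal\to\Omega^1_X(P)$.

Consider the bundle
$$
\Ecal'=\Sym^M\Vcal\otimes\pi^*\Ocal_X(TQ_1-D).
$$
It is a subsheaf of $\pi^*\Ecal$ of the same rank. Indeed, over $Q_j$ with $j\ge1$ this follows from $z-1\le\lfloor z\rfloor$. Over $Q_0$ the bundle $\Sym^M\Vcal$ has local basis $\tau^{\nu_1}u^\nu$, and $\delta\nu_1+1\ge\lceil\delta\nu_1\rceil$.

By Lemma \ref{LemmaSemistable} the bundle $\Ecal'$ is semistable. Its slope is
$$
e\left(-\frac{\delta M}{m}+T-n\right)=2ge.
$$
A non-zero morphism $\Ecal\to\Omega^1_X(P)$ would induce a non-zero morphism from $\Ecal'$ to a line bundle of degree $(2g-1)e$. This is impossible by semistability.
\end{proof}

\section{A lower bound for twisted heights}\label{SecLower}

\subsection{Notation and result} Keep the notation of Paragraph \ref{SecSetup} and fix $P\in U(K)$. For a non-zero vector $f=(f_1,\ldots,f_m)\in K^m$ we define
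$$
\|f\|_v=\begin{cases}
\max_i\ |f_i|_v\,e^{\ell_v(\Lambda_i)}&\mbox{ if }\ell_{0,v}=0,\\[2pt]
\max\left\{|f_1|_v\,e^{-\delta\ell_{0,v}},\ |f_2-f_1|_v,\ \ldots,\ |f_m-f_1|_v\right\}&\mbox{ if }\ell_{0,v}>0.
\end{cases}
$$
The \emph{twisted height} of $f$ is $\hfrak(f)=\sum_v\omega_v\log\|f\|_v$.

The product formula applied to one non-zero coordinate gives, essentially, $\hfrak(f)\ge-\delta H$. The next theorem replaces $\delta H$ by a constant multiple of $\delta H/m$, at the cost of an error that is independent of $H$ and of the $\Lambda_i$.

\begin{theorem}\label{ThmLower} Suppose that $a\ge m$. Suppose that $\Lambda_1,\ldots,\Lambda_m$ are $\delta$-separated and that their coefficients have absolute value at most $\lambda\le1$. If $g\ge1$, suppose also that $\lambda^2\max\{M,H\}\le1$. Then every non-zero $f\in K^m$ satisfies
$$
\hfrak(f)\ge-c_1\left(\frac{\delta H}{m}+m^2\right).
$$
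\end{theorem}

We first record some consequences of the hypotheses. By Lemma \ref{LemmaNeron} we have $\lambda(h_j-H)=O(1)$. Hence
\begin{equation}\label{EqDegZero}
\sum_v\omega_v\ell_v(\Lambda)=O(1)
\end{equation}
for every $\Q$-divisor $\Lambda$ of degree $0$ supported on $D$ whose coefficients are bounded by $\lambda$. Separation gives $\delta\le2\lambda$. So $T\ll m\le 2\lambda a$, and
\begin{equation}\label{EqTh}
Th_1=TH+O(a).
\end{equation}
Finally, the coefficients of the divisors $E_y$ are bounded by $A=\lceil M\lambda\rceil+T+1$. Since $m^2\le M$ and $(M\lambda)^\rho\le M$, we have
\begin{equation}\label{EqA}
A^\rho\ll M.
\end{equation}

\subsection{The determinant} For a multi-index $\beta$ with $|\beta|=M-a$, define a linear form on $\Fcal$ by
$$
C_\beta(F)=\sum_{y\ge\beta}F_y(P)\binom{y}{\beta}f^{y-\beta}.
$$
Write $F(P;x)=\sum_yF_y(P)x^y$. The numbers $C_\beta(F)$ are the coefficients of the homogeneous part of degree $M-a$ of the polynomial $F(P;f+x)$. This part equals $\partial_f^aF(P;x)/a!$, where $\partial_f$ is the derivative in the direction $f$. As $f\ne0$, the operator $\partial_f^a$ maps forms of degree $M$ onto forms of degree $M-a$. So Theorem \ref{ThmInterpolation} shows that the $J_{\nu,l}$ and the $C_\beta$ are jointly linearly independent on $\Fcal$.

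Take the basis of $\Fcal$ formed by the elements $\sigma x^y$, with $\sigma$ in the basis of $L(E_y)$ given by Lemma \ref{LemmaBasis}. Consider the matrix whose rows are the $J_{\nu,l}$ and the $C_\beta$ evaluated on this basis. It has a non-zero minor $\Delta\in K^\times$ that involves all the rows.

Let $I_0$ be the number of rows $J_{\nu,l}$ and let $I_1$ be the number of rows $C_\beta$. The number of multi-indices $\nu$ with $|\nu|=M$ is
$$
\binom{M+m-1}{m-1}\le\left(\frac{M}{M-a}\right)^{m-1}\binom{M-a+m-1}{m-1}=\left(\frac{m}{m-1}\right)^{m-1}I_1<3I_1.
$$
By symmetry, the average of $\delta\nu_1$ over these multi-indices is $\delta M/m=m$. Hence
\begin{equation}\label{EqRows}
I_0\le3(m+1)I_1,\qquad\mbox{and also}\qquad\log(I_0+I_1)\ll M.
\end{equation}
Similarly, the average of each $\beta_i$ over the rows $C_\beta$ is $\bar\beta=(M-a)/m$. Note that
\begin{equation}\label{EqBeta}
\delta\bar\beta=m-1.
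\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{LemmaLocal} For every place $v$ of $K$ we have
$$
\frac{\log|\Delta|_v}{I_1}\le a\log\|f\|_v+T\ell_{1,v}-(m-1)\ell_{0,v}+\bar\beta\sum_{i=1}^m\ell_v(\Lambda_i)+mM\cdot O_v(1).
$$
\end{lemma}
\begin{proof} We estimate the entries in the column of $\sigma x^y$. Write $x^y=\sum_\nu\gamma_{y,\nu}u^\nu$. The $\gamma_{y,\nu}$ are non-negative integers with sum at most $2^M$. The binomial coefficients that occur below are also at most $2^M$.

The divisor $E_y$ does not involve $Q_0$. So Lemma \ref{LemmaBasis}(i) gives $\sigma=\Phi(w_0)$ for a polynomial $\Phi$. By \eqref{EqTaylor} and \eqref{EqA},
\begin{equation}\label{EqNabla}
\log\|\nabla^l\Phi\|_v\le M\cdot O_v(1)\qquad\mbox{for }0\le l\le\delta M=m^2.
\end{equation}
The entry in the row $J_{\nu,l}$ is $\gamma_{y,\nu}(\nabla^l\Phi)(0)$. Its absolute value is at most $\exp(M\cdot O_v(1))$.

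\emph{Case 1: $\ell_{0,v}=0$.} The entry in the row $C_\beta$ is $\sigma(P)\binom y\beta f^{y-\beta}$ if $y\ge\beta$, and it is $0$ otherwise. The $\ell_{j,v}$ are non-negative, so $\ell_v(E_y)\le\sum_iy_i\ell_v(\Lambda_i)+T\ell_{1,v}$. Write $y_i=\beta_i+(y_i-\beta_i)$ and note that $|y-\beta|=a$. By Lemma \ref{LemmaBasis}(ii) and \eqref{EqA}, the logarithm of the absolute value of the entry is at most
\begin{equation}\label{EqCase1}
a\log\|f\|_v+T\ell_{1,v}+\sum_i\beta_i\ell_v(\Lambda_i)+M\cdot O_v(1).
\end{equation}

\emph{Case 2: $\ell_{0,v}>0$.} Here $\ell_{1,v}=0$ and $\ell_v(\Lambda_i)=0$, by (L1). We perform two row operations that do not change $|\Delta|_v$.

First, we replace the $C_\beta(F)$ by the coefficients of the same form of degree $M-a$ in the variables $u$, namely
$$
C^*_\beta(F)=\sum_{\nu\ge\beta}F^*_\nu(P)\binom\nu\beta u(f)^{\nu-\beta}.
$$
The change of variables belongs to $GL_m(\Z)$, so this multiplies $\Delta$ by $\pm1$.

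Secondly, we subtract from $C_\beta^*$ the linear combination
$$
\sum_{\nu\ge\beta}\ \sum_{0\le l<\delta\nu_1}\binom\nu\beta u(f)^{\nu-\beta}\,t_0(P)^l\,J_{\nu,l}.
$$
Put $l_\nu=\lceil\delta\nu_1\rceil$. By \eqref{EqTaylor}, the entry of the new row in the column of $\sigma x^y$ is
$$
\sum_{\nu\ge\beta}\gamma_{y,\nu}\binom\nu\beta u(f)^{\nu-\beta}\,t_0(P)^{l_\nu}\,(\nabla^{l_\nu}\Phi)(w_0(P)).
$$
By (L2) we have
$$
\left|u(f)^{\nu-\beta}t_0(P)^{l_\nu}\right|_v\le e^{-\delta\beta_1\ell_{0,v}}\left(|f_1|_ve^{-\delta\ell_{0,v}}\right)^{\nu_1-\beta_1}\prod_{i\ge2}|f_i-f_1|_v^{\nu_i-\beta_i}\le e^{-\delta\beta_1\ell_{0,v}}\|f\|_v^a.
$$
Together with \eqref{EqNabla}, this shows that the logarithm of the absolute value of the entry is at most
\begin{equation}\label{EqCase2}
a\log\|f\|_v-\delta\beta_1\ell_{0,v}+M\cdot O_v(1).
\end{equation}

The bounds \eqref{EqCase1} and \eqref{EqCase2} do not depend on the column. We expand the determinant, which introduces a factor of at most $(I_0+I_1)!$ when $v$ is archimedean. The lemma follows from \eqref{EqRows} and \eqref{EqBeta}.
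\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLower}] Apply the product formula to $\Delta$. Lemma \ref{LemmaLocal}, \eqref{EqDegZero} and \eqref{EqTh} give
$$
0\le a\,\hfrak(f)+(T-m+1)H+O(mM).
$$
We have $T-m+1=n+2g+1$, $H/a=\delta H/m$, and $mM/a=m^2$. Dividing by $a$ gives the result.
\end{proof}

\section{The main estimate}\label{SecMain}

\subsection{The result}

\begin{theorem}\label{ThmMain} Suppose that $U$ has $n\ge3$ points at infinity, all of them $k$-rational. There is an effective constant $c$, depending only on $U\subseteq\A^r_k$, such that the following holds.

Let $K/k$ be a finite extension with $[K:\Q]=d$, let $S$ be a set of $s\ge 0$ primes of $K$, and let $m\ge2$ be an integer. Put
$$
\Psi=d_K^{\frac1{2(n-2)}}\cdot\exp\left(c\left(\frac{\log(d_KR_S)}{m}+dm^2+s\log m\right)\right).
$$
Then for all $P\in U(K)$ we have
$$
h(P)\le\Psi\cdot N_S(P)+\Psi^\rho.
$$
\end{theorem}

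The proof occupies the rest of this section. We will use the following standard count.

\begin{lemma}\label{LemmaCount} Let $(r_v)_v$ be real numbers, almost all zero, with $r_v\in\log|K^\times|_v$ for every finite place $v$. The number of $f\in K$ with $|f|_v\le e^{r_v}$ for all $v$ is at least $d_K^{-1/2}\exp(d\sum_v\omega_vr_v)$.
\end{lemma}
\begin{proof} Let $K$ have $n_1$ real and $n_2$ complex places. The conditions at the finite places define a lattice in $K\otimes\R$ of covolume $2^{-n_2}d_K^{1/2}\exp(-d\sum_{v\nmid\infty}\omega_vr_v)$. The other conditions define a compact symmetric convex body of volume $2^{n_1}\pi^{n_2}\exp(d\sum_{v|\infty}\omega_vr_v)$. By averaging, some translate of one half of this body contains at least $2^{-d}\cdot\mathrm{volume}/\mathrm{covolume}$ lattice points. Subtracting one of these points from all of them gives lattice points in the body. The result follows because $\pi/2>1$.
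\end{proof}

\subsection{Choice of parameters} We will choose a large constant $c_2$, and then a constant $m_0$ that is large in terms of $c_2$. We may assume that $m\ge m_0$, since the cases $2\le m<m_0$ follow from the case $m=m_0$ after enlarging $c$. Put
$$
w=\frac{\log(d_KR_S)}{d}+m^3,\qquad G=c_2\frac wm,\qquad J=\left\lceil\left(d_K^{1/2}m^se^{3dG}\right)^{\frac1{n-2}}\right\rceil,\qquad\Psi_0=64nwJ.
$$
Then $w/m\ge m^2$, so $G\ge c_2m^2$. Taking $m_0\ge2c_2$ we also have $G\le w/2$.

Let $N'=\sum_{v\notin S'}\omega_v\sum_j\ell_{j,v}$. We will prove that
\begin{equation}\label{EqGoal}
H\le\max\{\Psi_0N',\ \Psi_0^\rho\}.
\end{equation}
This implies the theorem. Indeed, each $Q_j$ is a pole of some coordinate function of $U$. So (L3) and Lemma \ref{LemmaNeron} give $N'\le N_S(P)+O(1)$ and $h(P)\ll1+H$. Moreover $\log w\ll w^{2/3}\le w/m$, whence
$$
\log\Psi_0\le\frac{\log d_K}{2(n-2)}+O\left(s\log m+\frac{dw}m\right),\qquad \frac{dw}{m}=\frac{\log(d_KR_S)}m+dm^2.
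$$

Suppose from now on that \eqref{EqGoal} fails. Put $a=\lfloor mH/(8w)\rfloor$, and let $M=ma$ and $\delta=m/a$ as before. Since $H>\Psi_0\ge8w$ and $w\ge m^3$, we have
\begin{equation}\label{EqParams}
a\ge m,\qquad M\le H,\qquad8w\le\delta H\le16w.
\end{equation}
Consider the following set of $J^{n-2}$ divisors with rational coefficients and degree $0$:
$$
\Lcal=\left\{\delta\sum_{j=2}^{n-1}e_j(Q_j-Q_1)\ :\ e_j\in\Z,\ 0\le e_j<J\right\}.
$$
Their coefficients are bounded by $\lambda=nJ\delta\le\Psi_0/(4H)$. As \eqref{EqGoal} fails, we have
\begin{equation}\label{EqLambda}
\lambda\le1/4,\qquad\lambda N'\le1,\qquad N'\le H/2,\qquad\mbox{and}\qquad\lambda^2H\le1\ \mbox{ if }g\ge1.
\end{equation}
Two distinct elements of $\Lcal$ differ in some coefficient by a number of absolute value between $\delta$ and $1/4$. Hence any $m$ distinct elements of $\Lcal$ satisfy the hypotheses of Theorem \ref{ThmLower}. For each such choice, \eqref{EqParams} gives
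\begin{equation}\label{EqLowerUsed}
\hfrak(f)\ge-17c_1\frac wm\qquad\mbox{for all non-zero }f\in K^m.
\end{equation}
We will construct a choice of divisors and a vector $f$ that contradict this.

\subsection{The boxes} For $v\in S$ write $\log|K^\times|_v=\varpi_v\Z$ with $\varpi_v>0$. Then
\begin{equation}\label{EqVarpi}
\sum_{v\in S}\omega_v\varpi_v=\frac{\log R_S}{d}\le w.
\end{equation}
For archimedean $v$ put $q_v=\delta\ell_{0,v}$. For $v\in S$ let $q_v$ be the largest element of $\varpi_v\Z$ not exceeding $\delta\ell_{0,v}$. By \eqref{EqParams}, \eqref{EqLambda} and \eqref{EqVarpi},
\begin{equation}\label{Eqq}
q:=\sum_{v\in S'}\omega_vq_v\ge\delta(H-N')-w\ge3w.
\end{equation}

Divide $[0,1)$ into $m$ intervals of equal length. Classify the divisors $\Lambda\in\Lcal$ according to the intervals that contain the fractional parts of $\ell_v(\Lambda)/\varpi_v$ for $v\in S$. We obtain a subset $\Lcal'\subseteq\Lcal$ with
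\begin{equation}\label{EqLprime}
\#\Lcal'\ge J^{n-2}m^{-s}\ge d_K^{1/2}e^{3dG}
\end{equation}
and real numbers $\alpha_v$ for $v\in S$, with the following property. For $\Lambda\in\Lcal'$ and $v\in S$, the number
$$
r_v(\Lambda):=-\varpi_v\lfloor\ell_v(\Lambda)/\varpi_v\rfloor\in\varpi_v\Z
$$
satisfies
\begin{equation}\label{EqRounding}
\alpha_v-\frac{\varpi_v}m\le r_v(\Lambda)+\ell_v(\Lambda)\le\alpha_v.
\end{equation}
Choose real numbers $\alpha_v$ for the archimedean places in such a way that
\begin{equation}\label{EqAlpha}
\sum_{v\in S'}\omega_v\alpha_v=q-G.
\end{equation}
For archimedean $v$ put $r_v(\Lambda)=\alpha_v-\ell_v(\Lambda)$, and for $v\notin S'$ put $r_v(\Lambda)=0$. Define
$$
B(\Lambda)=\{f\in K^\times:\log|f|_v\le r_v(\Lambda)\mbox{ for all }v\}\qquad(\Lambda\in\Lcal').
$$

By \eqref{EqDegZero} and the bound $\lambda N'\le1$, we have $\sum_{v\in S'}\omega_v\ell_v(\Lambda)=O(1)$. Hence \eqref{EqVarpi}, \eqref{EqRounding} and \eqref{EqAlpha} give
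$$
q-G-\frac wm-O(1)\le\sum_v\omega_vr_v(\Lambda)\le q-G+O(1).
$$
The implicit constants do not depend on $c_2$. So if $c_2$ is large enough we obtain
\begin{equation}\label{EqVolume}
q-2G\le\sum_v\omega_vr_v(\Lambda)<q-\log2.
\end{equation}
By \eqref{Eqq} we have $q-2G\ge2w$, so that $d_K^{-1/2}e^{d(q-2G)}\ge2$. Removing $0$ from the count in Lemma \ref{LemmaCount}, we find
\begin{equation}\label{EqBoxCount}
\#B(\Lambda)\ge\tfrac12\,d_K^{-1/2}e^{d(q-2G)}.
\end{equation}

\subsection{The box principle} Let $\Sigma$ be the set of $v\in S'$ with $\ell_{0,v}>0$. Note that $q_v=0$ for $v\in S'\smallsetminus\Sigma$. For $v\in\Sigma$ we have $\ell_v(\Lambda)=0$ by (L1), so $r_v=r_v(\Lambda)$ does not depend on $\Lambda$, and $r_v\le\alpha_v$.

For $v\in\Sigma$, partition the ball of radius $e^{r_v}$ about $0$ in $K_v$ into sets of diameter at most $e^{r_v-q_v}$. If $v$ is finite, $e^{d\omega_vq_v}$ sets suffice. If $v$ is archimedean, $(4e^{q_v})^{d\omega_v}$ sets suffice. A \emph{cell} is a product of such sets, one for each $v\in\Sigma$. There are at most $4^de^{dq}$ cells, and every element of every $B(\Lambda)$ belongs to exactly one of them.

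A cell contains at most one element of a given $B(\Lambda)$. Indeed, if $f\ne f'$ were two such elements, then \eqref{EqVolume} would give
$$
\sum_v\omega_v\log|f-f'|_v\le\sum_v\omega_vr_v(\Lambda)-q+\log2<0,
$$
against the product formula.

By \eqref{EqLprime} and \eqref{EqBoxCount}, there are at least $\frac12e^{d(q+G)}$ pairs $(\Lambda,f)$ with $\Lambda\in\Lcal'$ and $f\in B(\Lambda)$. As $G\ge c_2m^2$ we may assume that $e^G\ge8m$, so this number is at least $m$ times the number of cells. Therefore some cell contains elements
$$
f_1\in B(\Lambda_1),\ \ldots,\ f_m\in B(\Lambda_m)
$$
for $m$ \emph{distinct} divisors $\Lambda_1,\ldots,\Lambda_m\in\Lcal'$.

\begin{proof}[End of the proof of Theorem \ref{ThmMain}] We estimate the twisted height of the non-zero vector $f=(f_1,\ldots,f_m)$ with respect to these divisors.
\begin{itemize}
\item Let $v\in\Sigma$. Then $|f_i-f_1|_v\le e^{r_v-q_v}$. Also $|f_1|_ve^{-\delta\ell_{0,v}}\le e^{r_v-q_v}$, because $q_v\le\delta\ell_{0,v}$. Hence $\log\|f\|_v\le\alpha_v-q_v$.
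\item Let $v\in S'\smallsetminus\Sigma$. Then $\log\|f\|_v\le\max_i\left(r_v(\Lambda_i)+\ell_v(\Lambda_i)\right)\le\alpha_v=\alpha_v-q_v$.
\item Let $v\notin S'$. The $f_i$ are $v$-integral, so $\log\|f\|_v\le\lambda\sum_j\ell_{j,v}$.
\end{itemize}
Adding these estimates and using \eqref{EqLambda} and \eqref{EqAlpha}, we get
$$
\hfrak(f)\le(q-G)-q+\lambda N'\le1-c_2\frac wm.
$$
For $c_2>17c_1+1$ this contradicts \eqref{EqLowerUsed}. Hence \eqref{EqGoal} holds, and the theorem follows.
\end{proof}

\section{Applications}

In this section $d$ is an upper bound for $[K:\Q]$, and implicit constants may depend on it. We use the elementary estimate
\begin{equation}\label{EqOmega}
\#S\ll_d\frac{\log R}{\log_2R},\qquad R=\max\{100,R_S\}.
\end{equation}
It holds because at most $d$ primes of $K$ lie over each rational prime divisor of $R_S$.

\subsection{Arbitrary hyperbolic curves}

\begin{theorem}\label{ThmAllCurves} Let $U\subseteq\A^r_k$ be a hyperbolic affine curve and let $d\ge1$. There is an effective $\kappa$, depending only on $U$, $k$ and $d$, with the following property. For every $K/k$ with $[K:\Q]\le d$, every finite set $S$ of primes of $K$, and every $P\in U(K)$, we have
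$$
h(P)\le d_K^\kappa\cdot R^{\kappa(\log_3R)/\log_2R}\cdot(1+N_S(P)),\qquad R=\max\{100,R_S\}.
$$
\end{theorem}
\begin{proof} If $n\ge3$ let $\tilde X=X$. Otherwise $g\ge1$, and we let $\tilde X\to X$ be a geometrically connected \'etale cover of degree at least $3$. One can use the pull-back of multiplication by $2$ on the Jacobian. Let $\tilde U$ be the preimage of $U$. It has at least three points at infinity. Take a finite extension $\tilde k/k$ over which the cover and all these points are defined.

The map $\tilde U\to U$ is finite. So we can embed $\tilde U$ in an affine space using the coordinates $z_1,\ldots,z_r$ of $U$ together with finitely many functions integral over $O_{\tilde k}[z_1,\ldots,z_r]$.

Let $\tilde P$ be a point above $P$, let $\tilde K=K\tilde k(\tilde P)$, and let $\tilde S$ be the set of primes of $\tilde K$ above $S$. The degree $[\tilde K:K]$ is bounded, and
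$$
h(P)\le h(\tilde P),\qquad N_{\tilde S}(\tilde P)\ll N_S(P),\qquad\log R_{\tilde S}\ll\log R,\qquad \#\tilde S\ll\#S.
$$
By the Chevalley--Weil theorem for the \'etale cover of projective curves $\tilde X\to X$, the extension $\tilde K/K$ is unramified outside the primes above a fixed computable integer. See Section 10.3 of \cite{BombieriGubler}, and \cite{BSS} for an explicit version. As the degrees are bounded, it follows that $\log d_{\tilde K}\ll1+\log d_K$.

Apply Theorem \ref{ThmMain} to $\tilde P$ with $m=\lceil\log_2R\rceil\ge2$. By \eqref{EqOmega},
$$
\log\Psi\ll\log d_K+\frac{\log R}{m}+m^2+\frac{\log R}{\log_2R}\log m\ll\log d_K+\frac{\log R\,\log_3R}{\log_2R},
$$
which proves the result.
\end{proof}

Theorem \ref{ThmIntroMain} is the case where $K=k$ and $S$ is the set of primes at which $P$ is not integral.

\subsection{Integral points}\label{SecSiegel}

\begin{proof}[Proof of Corollary \ref{CoroIntroSiegel}] Theorem \ref{ThmAllCurves} gives a computable bound for the height of the $S$-integral points, and the points of $\A^r(k)$ of bounded height can be listed.

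For the second assertion we may assume that $F$ is non-constant and irreducible over $\Q$. The singular points of the curve $F=0$ form a computable finite set. If $F$ is not absolutely irreducible, this set contains all the rational points. Otherwise let $U$ be the normalization of the curve, embedded by functions integral over $\Z[x,y]$. Each non-singular integer solution lifts to a point of $U(\Q)$ with integer coordinates. If $U$ is hyperbolic, these points can be listed by the first assertion. If it is not, the curve has genus $0$ and at most two places at infinity. This case reduces to congruences and binary quadratic equations, and an algorithm for it is given in \cite{PoulakisVoskos}.
\end{proof}

\subsection{Points of bounded degree}\label{SecDisc}

\begin{proof}[Proof of Theorem \ref{ThmIntroDisc}] Let $S$ be the set of primes at which $P$ is not integral, so that $R_S=\rad(P)$ and $N_S(P)=0$. Apply Theorem \ref{ThmMain} with a fixed integer $m\ge\max\{2,4c/\epsilon\}$. We get
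$$
h(P)\le\Psi^\rho\ll_\epsilon d_K^{\theta(g,n)}(d_KR_S)^{\epsilon/2}\,m^{2c\#S}.
$$
By \eqref{EqOmega}, the last factor is $O_\epsilon(R_S^{\epsilon/2})$.
\end{proof}

\subsection{Elliptic curves}\label{SecSzpiro}

\begin{proof}[Proof of Theorem \ref{ThmIntroSzpiro}] Let $U$ be the complement in $X$ of the poles of $j$; for the last assertion, remove only the $n$ given rational poles. In both cases the regular functions on $U$ are integral over $k[j]$. After scaling, we may assume that the coordinates of $U$ are integral over $O_k[j]$.

Let $P\in X(K)$ be such that $j(P)$ is the invariant $j_E$ of $E$. Then $P\in U(K)$. The point $P$ is integral at every prime where $j_E$ is integral, and in particular at every prime of good reduction. Hence $\rad(P)\le N_E$. Moreover $h(j_E)\ll1+h(P)$, because $h(P)$ is a height attached to an ample divisor of $X$.

By Proposition 2.1 in \cite{Silverman} we have
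$$
12h(E)\le h(j_E)+\frac{\log\mathrm{Norm}(\Upsilon_E)}{[K:\Q]}+O(1),
$$
where $\Upsilon_E$ is the minimal discriminant ideal divided by the denominator ideal of $j_E$. The ideal $\Upsilon_E$ is supported on the primes of bad reduction. Its exponent at a prime is $\min\{\mathrm{ord}(\Delta),3\,\mathrm{ord}(c_4)\}$ for a minimal Weierstrass equation, and minimality bounds this in terms of $d$. Therefore
$$
h(E)\le O(1+h(P)+\log N_E).
$$
Since $h(E)$ is bounded below by an absolute constant, the result follows from Theorems \ref{ThmAllCurves} and \ref{ThmIntroDisc}.
\end{proof}

\subsection{Classical $abc$ triples}\label{SecABC} Theorem 1.10 of \cite{PastenShimura} states that
\begin{equation}\label{EqProduct}
\prod_{p|abc}v_p(abc)\ll_\epsilon\rad(abc)^{8/3+\epsilon}
\end{equation}
for coprime positive integers with $a+b=c$. Following \cite{PastenInventiones}, we use it to separate the primes according to the size of their exponents. This is our only use of modularity, and we make no claim of effectivity here.

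\begin{proof}[Proof of Corollary \ref{CoroIntroABC}] Embed $U=\PP^1\smallsetminus\{0,1,\infty\}$ by means of the functions $z$, $1/z$ and $1/(1-z)$, and let $P$ be the point $z=a/c$. Then $h(P)\ge\log c$. Write $L=\log\rad(abc)$, and let $S$ be the set of primes with $v_p(abc)>\exp(L^{2/3})$. By \eqref{EqProduct} we have $\#S\ll L^{1/3}$. Also,
$$
N_S(P)=\sum_{p\notin S}v_p(abc)\log p\le L\exp(L^{2/3}).
$$
Apply Theorem \ref{ThmMain} with $K=\Q$ and $m=1+\lceil L^{1/3}\rceil$. Then $\log\Psi\ll L^{2/3}$, and
$$
\log c\le\Psi\cdot\left(1+L\exp(L^{2/3})\right).
$$
Taking logarithms gives the result.
\end{proof}

\end{document}
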